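\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathcal D}
\newcommand{\Ord}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\Zs}{\mathcal Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathbf H}
\newcommand{\Inf}{\mathbf I}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{The Exponent $1/4$ Is Optimal: Worst-Case Hardness of\\ Minimum $k$-Union and Small Set Vertex Expansion}
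\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Minimum $k$-Union (M$k$U) asks for $k$ out of $m$ given sets whose union is as small as possible. Chlamt\'a\v{c}, Dinitz and Makarychev [SODA '17] gave an $m^{1/4+\eps}$-approximation. They showed that it is optimal if a conjecture about random hypergraphs holds.

We prove optimality from a worst-case assumption. Unless 3SAT with $N$ clauses can be solved in time $2^{O(N^{1/2+\delta})}$ for every $\delta>0$, no polynomial-time algorithm approximates M$k$U within $m^{1/4-\eps}$, or within $n^{1-\eps}$ on a universe of size $n$. Small Set Vertex Expansion in $n$-vertex graphs is hard within $n^{1/4-\eps}$ under the same assumption.

The reduction is deterministic and does not use the PCP theorem. It stores a satisfying assignment in a subspace that is almost invariant under a list of matrices. The analysis passes from arbitrary sets to subspaces by the polynomial Freiman--Ruzsa theorem, and from subspaces to exact solutions by working over a division algebra.
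\end{abstract}

\section{Introduction}

Among $m$ given sets, which $k$ have the smallest union? This is the \emph{Minimum $k$-Union} problem (M$k$U). In the incidence graph of the set system it asks for $k$ left vertices with few neighbors, and in that form it is called \emph{Small Set Bipartite Vertex Expansion} (SSBVE). For sets of size two it is the minimization version of Densest $k$-Subgraph (D$k$S).

Chlamt\'a\v{c}, Dinitz and Makarychev~\cite{CDM} approximate M$k$U within $m^{1/4+\eps}$, improving the $O(\sqrt m)$ bound of~\cite{CDKKR}. We show that their exponent cannot be improved unless 3SAT has a very fast algorithm.

\subsection{Random models and worst case hardness}

The exponent $1/4$ comes from the log-density framework~\cite{BCCFV,CDK}. One determines when local counting stops detecting a solution planted in a random instance, and then designs a worst-case algorithm that reaches this threshold. The evidence that such algorithms are optimal has consisted of average-case conjectures and integrality gaps.

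In particular, \cite{CDM} derives two lower bounds for M$k$U from the Hypergraph Dense versus Random conjecture: $m^{1/4-\eps}$ in the number of sets and $n^{1-\eps}$ in the number of elements. We obtain both from 3SAT. To our knowledge, no log-density exponent had been proved optimal from a worst-case assumption.

\subsection{Problem Definitions and Assumptions}

Write $\Gamma(S)$ for the neighborhood of a vertex set $S$.

\begin{definition}
An instance of M$k$U, or equivalently of SSBVE, is a bipartite graph $(U,V,E)$ with $|U|=m$ and $|V|=n$, and an integer $k$. The goal is to minimize $|\Gamma(S)|$ over all $S\subseteq U$ of size $k$.
\end{definition}

\begin{definition}
An instance of \emph{Small Set Vertex Expansion} (SSVE) is a graph and an integer $k$. The goal is to minimize $|\Gamma(S)\setminus S|/|S|$ over nonempty sets of at most $k$ vertices.
\end{definition}

\emph{Almost-ETH}~\cite{Man26} states that for no $\delta>0$ can 3SAT with $N$ clauses be solved in time $2^{O(N^{1-\delta})}$. We do not assume ETH itself, a refutation of which has been announced~\cite{OAI}. Our bounds for polynomial time need less than Almost-ETH.

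\subsection{Our Results and Techniques}

\begin{theorem}\label{thm:main}
Fix an integer $q\ge2$ and $\eps,\delta>0$. There is a deterministic reduction, running in time $2^{O(N^{1/2+\delta})}$, that maps a 3CNF formula $\varphi$ with $N$ clauses to an instance of M$k$U with $n\le m^{1/q+\eps}$ and $m^{1/q-\eps}\le k\le m^{1/q}$, such that:
\begin{itemize}
\item if $\varphi$ is satisfiable, some $S\subseteq U$ of size $k$ has $|\Gamma(S)|\le m^{1/q^2+\eps}$;
\item otherwise, every $S\subseteq U$ of size at most $2k$ has $|\Gamma(S)|\ge m^{-\eps}|S|$.
\end{itemize}
\end{theorem}

The gap is $m^{1/q-1/q^2-3\eps}$, and $\log m=O(N^{1/2+\delta})$. Taking $q=2$, and then $q$ large, gives the following.

\begin{corollary}\label{cor:main}
Suppose that for some $\delta>0$, 3SAT with $N$ clauses cannot be solved in time $2^{O(N^{1/2+\delta})}$. Then for every $\eps>0$, M$k$U has no polynomial-time approximation within $m^{1/4-\eps}$ or within $n^{1-\eps}$. Under Almost-ETH the same holds for time $2^{(\log m)^{2-\eps}}$.
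\end{corollary}

\begin{theorem}\label{thm:ssve}
Under the first assumption of Corollary~\ref{cor:main}, SSVE on $n$ vertices has no polynomial-time $n^{1/4-\eps}$-approximation, even if the algorithm may output up to $2k$ vertices.
\end{theorem}

In our instances $U$ is a vector space over $\F_2$, the neighbors of a vector are its images under a few linear maps, and the intended solution is a subspace. A space of dimension $D$ has $2^D$ points, but a subspace of it can carry about $D^2$ bits. This makes a subexponential reduction possible. The proof has three parts.

First, we reduce to M$k$U from the problem of finding a subspace that is almost invariant under given matrices (Section~\ref{sec:sets}). A polarization argument in the spirit of Ar\i kan~\cite{Ari}, combined with the theorem of Gowers, Green, Manners and Tao~\cite{GGMT}, shows that when there is no such subspace, every small set expands almost losslessly. The exact exponent comes from this step.

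Second, we encode 3SAT by a very small number of equations over a division algebra $\D$ of degree $L\approx\sqrt N$ (Section~\ref{sec:system}). One element of $\D$ holds about $L^2$ bits, but it specializes to $L\times L$ matrices. Dimensions over $\D$ are integers, so a bound of constant size on a rank has exact algebraic consequences.

Third, we express these equations as almost invariance, first over $\D$ and then over $\F_2$ (Section~\ref{sec:reduction}). This costs a factor exponential in a power of the number of unknowns, which is why that number must be so small.

\subsection{Related Work}

Worst-case hardness for M$k$U follows from hardness for D$k$S. Khot~\cite{Khot} ruled out a PTAS for D$k$S. Manurangsi proved almost-polynomial hardness under ETH~\cite{Man17}, and a factor $2^{(\log n)^{1-\eps}}$ under Almost-ETH~\cite{Man26}. Applebaum~\cite{App} obtained polynomial hardness for the hypergraph version from cryptographic assumptions. Integrality gaps at the log-density threshold appear in~\cite{CDM,CM,JPRX}. Forbes and Guruswami~\cite{FG} asked about the complexity of dimension expansion, which is close to our intermediate problem.

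We use several earlier ideas. Lemma~\ref{lem:ext} is a noncommutative version of the low-rank moment matrix arguments of Khot and Saket~\cite{KS} and of Guruswami, Ren and Tang~\cite{GRT}, and its last step is the binomial rank bound of~\cite{GRT}. Claim~\ref{clm:comm} is a form of rank concentration~\cite{ASS,FSS}. Isolating products by progression-free sets comes from fast matrix multiplication~\cite{CW}. Our grid test is a rank-metric relative of the bivariate test of Polishchuk and Spielman~\cite{PS}, whose use of routing networks we also follow.

\section{From subspaces to sets}\label{sec:sets}

Fix $q\ge2$. Vector spaces over a division algebra are right vector spaces, and matrices act on the left.

\begin{definition}
An \emph{operator instance} is a vector space $G=G_1\oplus\dots\oplus G_T$ with a list of linear operators $A_i$ and tolerances $w_i\in(0,1]$. Its \emph{complexity} is the maximum of $T$, the number of operators, and the numbers $1/w_i$. For $\tau\subseteq[T]$ let $G_\tau=\bigoplus_{t\in\tau}G_t$. For a subspace $H$ put
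\[
\df_A(H)=\frac{\dim(H+AH)-\dim H}{\dim G},\qquad
\dist(H)=\min_\tau\frac{\dim(H+G_\tau)-\dim(H\cap G_\tau)}{\dim G}.
\]
The instance is \emph{$\eps$-planted} if some subspace $W$ with $\dim W\ge(1/q-\eps)\dim G$ has $\df_{A_i}(W)\le w_i$ for all $i$, and its projection to each block $G_t$ has dimension at most $\dim G_t/q$.

It is \emph{$(\theta,\eps)$-rigid} if every finitely supported random subspace $H$ with $\E\df_{A_i}(H)\le\theta\sqrt{w_i}$ for all $i$ satisfies $\E\dist(H)\le\eps$.
\end{definition}

\begin{lemma}\label{lem:sets}
For every small $\eps>0$ there is a $\theta$ with the following property. From an operator instance over $\F_2$ of dimension $D$ and complexity $D^{o(1)}$ one can construct, in time $2^{D^{1+o(1)}}$, an instance of M$k$U with $n\le m^{1/q+O(\eps)}$ and $k=\lfloor m^{1/q-\eps}\rfloor$. If the operator instance is $\eps$-planted, some $k$-set has at most $m^{1/q^2+O(\eps)}$ neighbors. If it is $(\theta,\eps)$-rigid, every $S\subseteq U$ with $|S|\le2k$ has at least $m^{-O(\eps)}|S|$ neighbors.
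\end{lemma}

In this section, entropies (in bits) and dimensions are divided by $D$. The Ruzsa distance is $d[X;X']=\Ent(\tilde X+\tilde X')-\frac12\Ent(X)-\frac12\Ent(X')$, where $\tilde X,\tilde X'$ are independent copies. We use two results on $G$-valued random variables.
\begin{itemize}
\item \emph{Entropic Balog--Szemer\'edi--Gowers} (\cite{Tao}; \cite[Appendix A]{GGMT}). If $Z=X+X'$, then
\[
\E_z\,d[(X|Z=z);(X'|Z=z)]\le3\Inf(X;X')+2\Ent(Z)-\Ent(X)-\Ent(X').
\]
\item \emph{Polynomial Freiman--Ruzsa}~\cite{GGMT}. Some subspace $H$, with uniform distribution $U_H$, satisfies $d[X;U_H]+d[X';U_H]\le11d[X;X']$.
\end{itemize}
It follows from the definition of $d$ that $|\Ent(X)-\dim H|$ and $\Ent(X\bmod H)$ are at most $2d[X;U_H]$.

\begin{claim}\label{clm:pfr}
Let $Z=X+X'$ and $\Delta=\Ent(X)+\Ent(X')+\Ent(Z)-\frac32\Ent(X,X')$. There are subspaces $H_z$ such that $\Inf(X;Z)$, $\Ent(X\bmod H_Z\mid Z)$ and $|\E\dim H_Z-\Ent(X)|$ are $O(\Delta)$, and every operator $A$ satisfies
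\[
\E\df_A(H_Z)\le\Ent(X+AX')-\Ent(X)+O(\Delta).
\]
\end{claim}

\begin{proof}
Any two of $X,X',Z$ determine the third. So their three mutual informations sum to $2\Delta$, and each entropy is within $\Delta$ of $e=\frac12\Ent(X,X')$. The two results above give subspaces $H_z$ with $\E\dim H_Z=e\pm O(\Delta)$, such that $X\bmod H_Z$ and $X'\bmod H_Z$ have entropy $O(\Delta)$ given $Z$.

Sample $Z_1$ from the law of $Z$ given $X$, and independently $Z_2$ from the law of $Z$ given $X'$. Let $J=(Z_1,Z_2)$ and $H^*=H_{Z_1}\times H_{Z_2}$. Then $\Inf(J;X,X')\le\Inf(Z;X)+\Inf(Z;X')$. For the map $\pi(x,x')=x+Ax'$ we get
\[
\E\dim H^*-O(\Delta)\le\Ent(X,X'\mid J)\le O(\Delta)+\Ent(X+AX')+\E\dim(H^*\cap\ker\pi).
\]
For the upper bound, reveal first the coset of $H^*$ and then the value of $\pi$. Hence
\[
\E\dim(H_{Z_1}+AH_{Z_2})\le\Ent(X+AX')+O(\Delta).
\]
Taking $A$ to be the identity shows that $H_{Z_1}+H_{Z_2}$ exceeds $H_{Z_2}$ by $O(\Delta)$ in expected dimension. So we may replace $H_{Z_2}$ by $H_{Z_1}$, which is distributed as $H_Z$.
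\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sets}]
Let $b=D^{o(1)}$ be an integer larger than both the complexity and $\log D$. Add the identity operator with tolerance $1/b$. Let $U=G^b$, so $m=2^{bD}$.

A \emph{circuit} is a sequence of permutations of the $b$ coordinates, which are free, and steps $x_j\leftarrow x_j+A_ix_{j+1}$, which cost $w_i$. It defines a linear bijection of $U$. A \emph{test} applies a circuit of cost at most $\eps b$ and then projects to a space $G_{\tau_1}\times\dots\times G_{\tau_b}$ of dimension at most $(1/q+K_0\eps)b$. Here $K_0$ is a large absolute constant. There are $2^{\mathrm{poly}(b)}=m^{o(1)}$ tests. Let $V$ be the disjoint union of their target spaces, and join each $x\in U$ to its images.

\emph{Completeness.} A step of cost $w$ maps $W^b$ into $W^b$ plus a space of dimension at most $w$. So the circuit of a test maps $W^b$ into $W^b$ plus a space of dimension at most $\eps b$. The image of $W^b$ under the test then has dimension at most $(1/q^2+O(\eps))b$. Take any $k$ points of $W^b$.

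\emph{Soundness.} Apply a circuit to a uniform point of $S$ to obtain $X=(X_1,\dots,X_b)$, and let $h_j=\Ent(X_j\mid X_{<j})$. Choose the circuit to maximize
\[
\sum_jh_j^2-\mathrm{cost}/\eps,
\]
and, subject to this, to maximize $\sum_j\Ent(X_{\le j})$. Its cost is at most $\eps b$.

A swap or a step on coordinates $j,j+1$ preserves $h_j+h_{j+1}$ and all other $h_i$. Comparing with a swap gives $h_{j+1}\le\Ent(X_{j+1}\mid X_{<j})\le h_j$. A step that raises $h_j$ by $\gamma>0$ then raises the sum of squares by at least $2\gamma^2$. Therefore
\[
\Ent(X_j+A_iX_{j+1}\mid X_{<j})\le h_j+\sqrt{w_i/\eps}.
\]

For $j<b$, apply Claim~\ref{clm:pfr} to $(X_j,X_{j+1})$ conditioned on each value of $X_{<j}$. We obtain a subspace $H_j$ determined by $X_{<j}$ and $Z_j=X_j+X_{j+1}$. The average value $\Delta_j$ of $\Delta$ is at most $\frac32(h_j-h_{j+1})+(\eps b)^{-1/2}$. For uniformly random $j$ the differences telescope, so $\E\df_{A_i}(H_j)=O(\sqrt{w_i/\eps})$. With a suitable $\theta=O(\eps^{-1/2})$, rigidity gives $\E\dist(H_j)\le\eps$.

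Let $G_{\tau_j}$ be closest to $H_j$, let $\tau_b=[T]$, and let $X_j'$ be the projection of $X_j$ to $G_{\tau_j}$. For $j<b$ we have $\E\dim G_{\tau_j}\le h_j+\E\dist(H_j)+O(\Delta_j)$. Since $\tau_j$ is determined by $X_{<j}$ and $Z_j$, we also have
\[
\Ent(X_j\mid X_{<j},\tau_j,X_j')\le\Ent(X_j\mid X_{<j},Z_j,X_j')+\Inf(X_j;Z_j\mid X_{<j})\le\E\dist(H_j)+O(\Delta_j).
\]
The pattern $\tau=(\tau_j)$ has entropy at most $bT/D=o(1)$. Let $\ell(\tau)$ be the dimension of its target space, and let the image of $S$ there have $2^{De(\tau)}$ points. Summing over $j$ gives
\[
\E\,\ell(\tau)\le\Ent(X)+O(\eps b),\qquad \E\,e(\tau)\ge\Ent(X'\mid\tau)\ge\Ent(X)-O(\eps b).
\]
Both $\Ent(X)-e(\tau)$ and $\ell(\tau)-e(\tau)$ are always nonnegative, so some $\tau$ makes both $O(\eps b)$. As $\Ent(X)\le b/q$, this $\tau$ defines a test. It maps $S$ onto at least $m^{-O(\eps)}|S|$ points.
\end{proof}

\section{Reduction from worst case instances}\label{sec:reduction}

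We now construct operator instances from formulas. Fix $0<\delta<1/10$. We use a large constant $C$ and a much larger constant $h$, which is a power of two. Unless stated otherwise, asymptotics are as $N\to\infty$.

\subsection{Preprocessing}

Let $F$ be a finite field of characteristic two and let $K=F(X,Y)$. For an integer $P$, let $\D_P$ be the $K$-algebra with generators $x_p,y_p$ for the primes $p\in(P,2P]$ and relations
\[
x_p^p=X,\qquad y_p^p=Y,\qquad x_py_p=\zeta_py_px_p.
\]
Here $\zeta_p\in F$ is a primitive $p$th root of unity, and generators for different primes commute. Each prime gives a symbol division algebra of degree $p$ with center $K$. A tensor product of central division algebras of coprime degrees is again a division algebra. See~\cite{GS} for these and the other standard facts on central simple algebras that we use.

We take $\D=\D_P\otimes\D_{P'}$, where $P=\lceil(1/2+2\delta)\ln N\rceil$ and $P'=(\log\log N)^{O(1)}$ tends to infinity. By the prime number theorem, $\D$ has degree $L=N^{1/2+2\delta+o(1)}$. We may choose $F$ to contain $\F_h$ and the $L$th roots of unity, with $|F|\ge L^{10}$ and $\log|F|=L^{o(1)}$ (Appendix~\ref{app:alg}).

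The $L^2$ \emph{monomials} $m_\gamma=\prod_px_p^{\gamma_{p,1}}y_p^{\gamma_{p,2}}$, with $0\le\gamma_{p,i}<p$, form a $K$-basis of $\D$. Let $\Ord$ be their $F[X,Y]$-span. The \emph{height} of an element of $\Ord$ is the largest degree of its coefficients.

\begin{definition}
A \emph{system} consists of linearly ordered nodes, arrows from earlier to later nodes, and relations. A relation is a sum of paths with common endpoints, each multiplied by a coefficient $X^aY^b$ with $a,b\in\mathbb Z$.

A \emph{representation} over a central division $K$-algebra assigns a vector space $M_\nu$ to each node and a linear map $M_{\nu'}\to M_\nu$ to each arrow from $\nu$ to $\nu'$, so that all relations vanish. Its \emph{width} is $\max_\nu\dim M_\nu$. A path $v$ from the first node to the last is \emph{complete}, and $\Phi(v)$ denotes the product of its maps.

Suppose we are given representations $\ev_z$, $z\in\Zs$, in which every $M_\nu$ is the algebra itself. The system is \emph{sound} if every representation of width at most $C$ satisfies
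\begin{equation}\label{eq:sound}
\Phi(v)=\ell\cdot\diag\big(\ev_{z_1}(v),\dots,\ev_{z_{C'}}(v)\big)\cdot r\qquad\text{for all complete }v,
\end{equation}
for some $0\le C'\le C$, some $z_i\in\Zs$, and some linear maps $\ell,r$.
\end{definition}

\begin{lemma}\label{lem:system}
From $\varphi$ one can compute, in time $2^{O(L)}$, an element $c^*\in\Ord\setminus K$ and a system with $O(\log^3C)$ nodes, $(\log\log N)^{O(1)}$ arrows, and exponents $a,b$ bounded in terms of $C$ alone. There are a set $\Zs$, representations $\ev_z$ over $\D$, and elements $c(z)$ such that:
\begin{enumerate}
\item The system is sound. The element $c^*$ and all values of the $\ev_z$ lie in $\Ord$ and have height $(\log N)^{O(1)}$.
\item The complete paths split into sequences $v^{(0)},\dots,v^{(hC-1)}$ with $\ev_z(v^{(j)})=c(z)^j\ev_z(v^{(0)})$. Each $\ev_z$ is nonzero on some complete path.
\item If $\varphi$ is satisfiable, then $c(z)=c^*$ for some $z$. Otherwise no $c(z)$ has the same minimal polynomial over $K$ as $c^*$.
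\end{enumerate}
\end{lemma}

We prove this lemma in Section~\ref{sec:system}.

Both steps below use a simple \emph{rounding} operation. If some of the operators span a unital algebra, then the sum of the images of $H$ under them is invariant and contains $H$. Passing to it changes every defect, and $\dist$, by at most a constant times the sum of the defects of those operators.

\subsection{First step: from the system to operators}

\begin{lemma}\label{lem:gadget}
For all $\theta,\eps$ there are $C,h$ for which one can construct from $\varphi$ an operator instance over $\D$ with blocks $G_t=\D^q$ and complexity $L^{o(1)}$. Each operator has the form $B^{-1}A'$, where $B,A'$ are matrices over $\Ord$ of height $L^{o(1)}$.

If $\varphi$ is satisfiable, all tolerances are met by a subspace $W=\bigoplus_ty_t\D$, with nonzero $y_t\in\Ord^q$ of height $L^{o(1)}$. Otherwise the instance is $(\theta,\eps)$-rigid.
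\end{lemma}

The intended subspace records the line spanned by $\ev_z(u)$ for many tuples $u$ of path combinations. The operators differentiate this line along curves, and its derivative will give us a representation.

\begin{proof}
Let $\V$ be the $\F_h$-span of the complete paths, so $|\V|=L^{o(1)}$. Writing $v^{(j)}=\xi^jv^{(0)}$, view its elements as vector polynomials in $\xi$ of degree less than $hC$. By the Chinese remainder theorem $\V=\bigoplus_{t\in\F_h}\V_t$, where the $t$-component is the remainder modulo $(\xi-t)^C$.

A \emph{curve} is a polynomial $\gamma(\lambda)$ of degree at most two with coefficients in $\V^q$, such that for each $t\in\F_h$ the $t$-component of $\gamma(t)$ is zero. An \emph{incidence} is a pair $(\gamma,t)$, and its \emph{point} is $(\gamma(t),t)$. Let $I$ be the number of incidences.

For $v\in\V^q$ let $\gamma_{t,v}$ be the curve with $t$-component $(\lambda-t)v_t$, and with $t'$-component $(\lambda-t)(\lambda-t')v_{t'}/(t-t')$ for $t'\ne t$. Then $\gamma_{t,v}(t)=0$ and $\gamma_{t,v}'(t)=v$. So
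\[
\pi_v:(\gamma,t)\mapsto(\gamma+\gamma_{t,v},t)
\]
is an involution that fixes the point and shifts the tangent direction by $v$. These maps form a free action of $\V^q$. We also allow $v$ to depend on the point.

\emph{The operators.} Let $G_0$ have one block $\D^q$ for each incidence, and let $G=G_0^C$, so $T=CI=L^{o(1)}$. Operators on $G_0$ act identically on the $C$ copies. Identify the $h$ blocks of a curve with the values of a $\D^q$-valued polynomial of degree less than $h$, and let $\partial$ differentiate all these polynomials. Put $D_v=\pi_v\partial\pi_v+\partial$. Let $\mathbf e_1,\dots,\mathbf e_q$ be the unit vectors. We use the following operators.
\begin{enumerate}
\item[(0)] Every map that copies one block to a block at the same point and kills all others.
\item[(1)] $\Pi_S\partial(1-\Pi_S)$ for $S\subseteq\F_h$, where $\Pi_S$ projects to the incidences with $t\in S$.
\item[(2)] $D_{v+v'}+D_v+D_{v'}$ for constant $v,v'$.
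\item[(3)] $\sum_\mu\mu D_{v_\mu\mathbf e_l}$ for $l\in[q]$ and $\sum_\mu\mu\otimes v_\mu\in\mathcal R$. Here $\mathcal R\subseteq K\otimes_{\F_2}\V$ is the additive group generated by the relations, extended in all ways to complete paths, and by the elements $\vartheta\otimes v+1\otimes\vartheta v$ for a fixed generator $\vartheta$ of $\F_h$. Only $O_C(1)$ scalars $\mu$ are needed.
\item[(4)] For $i,l\in[q]$ and $0\le j\le C$, the operator $D_v+A$. At the point $(u,t)$ we put $v=\xi^j(\xi-t)^{-C}u_i\,\mathbf e_l$. The matrix $A$ is block diagonal, with block $(c^*)^j(c^*-t)^{-C}\mathbf e_l\mathbf e_i^{\mathsf T}$ at that point. Note that $v\in\V^q$, because $(\xi-t)^C$ divides $u_i$.
\item[(5)] The block matrix $(D_{u_iv_j\mathbf e_l})_{i,j\le C}$ on $G_0^C$. Here $l\in[q]$, $\nu$ is a node, the $u_i$ are $\F_2$-combinations of paths from the first node to $\nu$, and the $v_j$ are $\F_2$-combinations of paths from $\nu$ to the last node.
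\end{enumerate}
The tolerances are $T^{-6}$ for (0), $h^{-1/2}$ for (1)--(4), and $2/C$ for (5).

\emph{Completeness.} Let $c(z)=c^*$. At a point $(u,t)$ take $y=\ev_z(u)$. If this is zero, call the point degenerate and take $y=\mathbf e_1$. By item 2 of Lemma~\ref{lem:system}, $\ev_z$ is a nonzero $\F_h$-linear map on the multiples of $(\xi-t)^C$. So at most $I/h$ incidences are degenerate. The operators (0) preserve $W$.

The unnormalized defect of an operator is the rank of the induced map $W\to G/W$. Consider a curve with a nondegenerate point. The polynomials $\ev_z(\gamma(\lambda))f(\lambda)$, for $f\in\D[\lambda]$ with $\deg f<h-2$, form a subspace of codimension two in its part of $W$. Their derivative at $t$ is $\ev_z(\gamma'(t))f(t)$ modulo $W$. So on $G_0$, up to an error of rank $O(I/h)$, the operator $\partial$ induces the block diagonal map $y\mapsto\ev_z(\gamma'(t))$, and $D_v$ induces $y\mapsto\ev_z(v)$.

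These block diagonal parts cancel in (1)--(4). In (5) they give, at each incidence, the matrix $(\ev_z(u_i)\ev_z(v_j)\mathbf e_l)_{i,j}$, which has rank at most one. All tolerances are therefore met when $h$ is large.

\emph{Soundness.} Let $H$ satisfy the hypothesis of rigidity. Round it using (0), at expected cost $O(\theta/T)$. Now $H$ is a direct sum of subspaces of the blocks, and these depend only on the point. Call a point \emph{proper} if its subspace is neither $0$ nor $\D^q$. It suffices to show that the expected fraction of incidences at proper points is at most $\eps/2$.

At each proper point choose a nonzero vector $y$ in its subspace and a nonzero functional $\psi$ vanishing on it. For an operator $A$, let $\beta(A)$ be the matrix of scalars $\psi A_{\iota\iota'}y$, indexed by blocks at proper points. Its rank is at most the unnormalized defect of $A$. We write $o_h(1)$ for quantities that tend to zero as $h\to\infty$ with $C,q,\theta$ fixed.

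First, $\beta(\partial)$ is nearly diagonal. On one curve, take a largest invertible submatrix whose row and column index sets are disjoint, say of size $\rho$. For random $S$, the rows in $S$ and columns outside $S$ have expected rank at least $\rho/4$. By maximality, the Schur complement is diagonal outside the $2\rho$ chosen indices. So the matrix is within rank $5\rho$ of a diagonal one. Averaging (1) over $S$ gives a $\D$-valued function $f$ on incidences with
\[
\E\operatorname{rank}\big(\beta(\partial)-\diag f\big)=o_h(1)I.
\]
Hence $\beta(D_v)$ is $\diag(f\circ\pi_v+f)$ up to twice this error. Each operator in (2)--(4) thus gives an equation on $f$ that fails at $o_h(1)I$ incidences in expectation.

Consider the orbits of $\V^q$ at proper points. Equation (2) tests that $f$ is affine on an orbit. By the linearity test of~\cite{BLR}, a map between groups that violates additivity on a fraction $\eta<1/6$ of pairs is $2\eta$-close to a homomorphism. So, after discarding an expected $o_h(1)$ fraction of all orbits, $f$ is $o_h(1)$-close to an affine function on each remaining orbit. Let $Q:\V^q\to\D$ be its additive part. For every $v$, the identity $f(\pi_v\iota)+f(\iota)=Q(v)$ holds on all but an $o_h(1)$ fraction of the orbit.

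If $Q$ violates an equation of type (3), it violates at least half of those with the same $l$, since $\mathcal R$ is a group. There are only $O(q^2C)$ equations of type (4). So, after discarding another $o_h(1)$ fraction, $Q$ satisfies all equations of both types.

Suppose that the matrix $(Q(uv\,\mathbf e_l))_{u,v}$, indexed by the paths into and out of $\nu$, has rank above $C$. A random $\F_2$-combination of its rows lies outside any given proper subspace of the row space with probability at least $1/2$, and likewise for columns. So the random $C\times C$ matrix in (5) has expected rank at least $C/4$. Such orbits therefore form an expected fraction $O(q\theta/\sqrt C)+o_h(1)$. There are $O(q\log^3C)$ pairs $(\nu,l)$. Choosing $C$ and then $h$ large, we may discard these orbits too and lose at most $\eps/2$ in total.

It remains to show that $\varphi$ is satisfiable if any orbit survives. Let its point be $(u,t)$, choose $i,l$ with $y_i\ne0$ and $\psi_l\ne0$, and put $Q_l(v)=Q(v\mathbf e_l)$. By (3), $Q_l$ is $\F_h$-linear and kills the extended relations.

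Let $M_\nu$ be the column space of the matrix above for $\nu$ and $l$. An arrow $a$ acts on these spaces by sending a column $\chi$ to the column $w\mapsto\chi(wa)$. This is a representation of width at most $C$, from which $Q_l(v)$ is read off as an entry of $\Phi(v)$. So $Q_l$ has the form~\eqref{eq:sound}. With $v=(\xi-t)^{-C}u_i$, the equations (4) become
\[
\sum_{a\le C'}\ell_a\,c(z_a)^j\ev_{z_a}(v)\,r_a=\psi_l\,(c^*)^j(c^*-t)^{-C}y_i,\qquad 0\le j\le C.
\]
They say that a functional vanishes on the first $C+1$ iterates of a vector under the matrix $\diag(c(z_1),\dots,c(z_{C'}),c^*)$. This matrix has size at most $C+1$, so the equations hold for all $j$.

Let $\mu$ be the product of the minimal polynomials of the $c(z_a)$ over $K$. Then $\psi_l\,\mu(c^*)(c^*-t)^{-C}y_i=0$. Since $\D$ is a division algebra, one of these irreducible polynomials vanishes at $c^*$. By item 3 of Lemma~\ref{lem:system}, $\varphi$ is satisfiable.
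\end{proof}

\subsection{Second step: evaluation on a grid}

\begin{lemma}\label{lem:grid}
The instance of Lemma~\ref{lem:gadget} can be converted to an instance over $\F_2$ of dimension $L^{1+o(1)}$ and complexity $L^{o(1)}$. The new instance is $\eps$-planted if $\varphi$ is satisfiable. It is $(\theta,\eps)$-rigid if the old one is $(2\theta,\eps/2)$-rigid.
\end{lemma}

We first treat one variable. Fix an even number $g$ of distinct nonzero elements $a$ of a field $E$. A \emph{family} is a sum $\mathcal H=\bigoplus_aH_a$ with $H_a\subseteq E^r$. By interpolation, view it as a space of vector polynomials of degree less than $g$. Let $\Pi$ keep the terms of degree less than $g/2$, and define
\[
\nu(\mathcal H)=\dim\mathcal H-2\dim(\mathcal H\cap\operatorname{Im}\Pi).
\]
Multiplication by $X^{g/2}$ maps $\mathcal H\cap\operatorname{Im}\Pi$ onto $\mathcal H\cap\ker\Pi$. So $\nu(\mathcal H)$ is the unnormalized defect of $\Pi$.

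\begin{claim}\label{clm:lift}
Each family $\mathcal H$ has a subspace $\mathcal H^\sharp\subseteq E(X)^r$ such that the following holds. For all families $\mathcal H_1,\dots,\mathcal H_j$ and every polynomial matrix $\pi$ of degree at most $d$ with $jr$ columns,
\[
\Big|\dim\pi\big(\textstyle\bigoplus_i\mathcal H_i^\sharp\big)-\E_a\dim\pi(a)\big(\bigoplus_iH_{i,a}\big)\Big|\le\big(djr+\sum_i\nu(\mathcal H_i)\big)/g.
\]
\end{claim}

\begin{proof}
The module $\{v\in E[X]^r: v(a)\in H_a\text{ for all }a\}$ has a reduced basis, that is, one whose leading coefficient vectors are independent. The degrees $e_1,\dots,e_r$ of this basis are at most $g$. Counting dimensions gives $\dim\mathcal H=\sum(g-e_i)$ and $\nu(\mathcal H)=\sum\min(e_i,g-e_i)$.

Let $B$ be the matrix of basis vectors with $e_i\le g/2$, and let $\mathcal H^\sharp$ be their span. The column degrees of $B$ sum to at most $\nu(\mathcal H)$. So do the codimensions of $\operatorname{Im}B(a)$ in $H_a$.

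The rank of $\pi\cdot\bigoplus_iB_i$ at $a$ is at most its generic rank. The deficit is at most the order of vanishing at $a$ of a largest nonzero minor. That minor has degree at most $djr+\sum_i\nu(\mathcal H_i)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:grid}]
Let $d=L^{o(1)}$ bound the heights, the old complexity, and $\log L$. Let $g=2d^{10}$. Choose a $g\times g$ grid of pairs $(a,b)$ of nonzero $L$th powers in $F$ at which all denominators $B$ are invertible. Such a grid exists because the product of their reduced norms has degree $L^{1+o(1)}$, while $|F|\ge L^{10}$.

For fixed $b$, the algebra $\Ord/(Y-b)$ acts on the free $F[X]$-module spanned by the $L$ monomials in the $x_p$. The generator $x_p$ acts by multiplication, and $y_p$ scales $x_p^i$ by $b^{1/p}\zeta_p^{-i}$. Elements of height $d$ act by matrices of degree $O(d)$. At $X=a$ this identifies the central simple algebra $\Ord_{ab}=\Ord/(X-a,Y-b)$ with $\mathrm{Mat}_L(F)$. Its simple module $M_{ab}\cong F^L$ thus has a basis adapted to the row of the grid, and symmetrically one adapted to the column.

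The new space is $\bigoplus_{a,b}M_{ab}^{qT}$, viewed over $\F_2$, with one block for each old block. Its operators are:
\begin{itemize}
\item each old operator, evaluated at all grid points, with tolerance $2w_i$;
\item $\Pi$ applied along all rows, and $\Pi$ applied along all columns, in the adapted bases, with tolerance $d^2/g$;
\item projection to one grid point times an element of an $\F_2$-basis of $F$, with tolerance $(g^3\log|F|)^{-2}$.
\end{itemize}

\emph{Completeness.} Take $\bigoplus_{t,a,b}y_tM_{ab}$. It occupies at most a $1/q$ fraction of each block and is preserved by the third family.

Left multiplication by a nonzero entry of $y_t$ on $\Ord$ has a nonzero determinant of degree $O(dL^2)$. The average order of vanishing of a polynomial on the grid is at most its degree divided by $g$~\cite{DKSS}. So $\E_{a,b}\dim y_tM_{ab}\ge(1-O(d/g))L$. The normalized dimension of $BW+A'W$ cannot increase under evaluation. Hence the old defects grow by $O(d/g)$.

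On a row, our subspace consists of the values of $y_tf$ with $\deg f<g$. The operator $\Pi$ keeps such a vector in the subspace when $f=f_0+X^{g/2}f_1$ with $\deg f_i<g/2-O(d)$. So its defect is $O(d/g)$. Columns are the same.

\emph{Soundness.} Round $H$ using the third family, at expected cost $O(\theta/g)$. Then $H=\bigoplus H_{ab}$ is $F$-linear. Put
\[
I_{ab}=\{v\in\Ord_{ab}^{qT}: vM_{ab}\subseteq H_{ab}\}.
\]
This is a right $\Ord_{ab}$-module, and in matrix coordinates it is a sum of $L$ copies of $H_{ab}$. We write it in the monomial basis, as a subspace of $F^r$ with $r=qTL^2$. On a line of the grid, the change from monomial to matrix coordinates has degree $O(d)$ and is invertible at each grid point. So using monomial coordinates raises $\nu$ by at most $O(dr)$.

Let $\eta$ be $d/g$ plus the sum of $\nu/(g^2r)$ over all rows and columns. The defects of the two line operators give $\E\eta=O(\theta d^{-4})$.

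Apply Claim~\ref{clm:lift} to each row, obtaining subspaces $I_b^\sharp\subseteq F(X)^r$. These form a family over the field $F(X)$. Since $\nu(\mathcal H)=2\dim(1-\Pi)\mathcal H-\dim\mathcal H$, the claim shows that this family has $\nu=O(\eta gr)$. Apply the claim again to obtain $I^\sharp\subseteq K^r=\D^{qT}$. For $j\le2$ and every matrix $\pi$ over $F[X,Y]$ of degree $O(d)$,
\begin{equation}\label{eq:lift}
\dim_K\pi\big((I^\sharp)^j\big)=\E_{a,b}\dim_F\pi(a,b)\big(I_{ab}^j\big)\pm O(\eta r).
\end{equation}

For $o\in\D$, right multiplication gives a map $I^\sharp\to K^r/I^\sharp$. By~\eqref{eq:lift} it has rank $O(\eta r)$ whenever $o$ is an $F$-combination of monomials. Since $|F|>r$, one such $o_0$ attains the maximum rank over all of $\D$. In a linear space of matrices over an infinite field, every member maps the kernel of a member of maximum rank into the image of that member~\cite{Fla}. So the kernel $I_0$ for $o_0$ satisfies
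\[
I_0\subseteq I_0\D\subseteq I^\sharp+I^\sharp o_0.
\]
Thus the $\D$-subspace $H'=I_0\D$ differs from $I^\sharp$ by $O(\eta r)$ dimensions over $K$.

Defects and distances to the spaces $G_\tau$ are fixed combinations of dimensions covered by~\eqref{eq:lift}. They therefore agree for $H$ and $H'$ up to $O(\eta)$. So $\E\df_{A_i}(H')\le2\theta\sqrt{w_i}$, rigidity gives $\E\dist(H')\le\eps/2$, and the original subspace has $\E\dist(H)\le\eps$.
\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\theta$ from Lemma~\ref{lem:sets}. Apply Lemma~\ref{lem:gadget} with $(2\theta,\eps/2)$, then Lemma~\ref{lem:grid}, then Lemma~\ref{lem:sets}. The field and the grid can be found by exhaustive search. The total time is $2^{L^{1+o(1)}}\le2^{O(N^{1/2+3\delta})}$. Rescaling $\eps$ and $\delta$ gives the theorem.
\end{proof}

\section{Constructing the system}\label{sec:system}

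We now prove Lemma~\ref{lem:system}. We write 3SAT as a system whose arrows are grouped into $(\log N)^{O(1)}$ arrays, and pack each array into one element of $\D_P$. A second packing, into $\D_{P'}$, leaves $(\log\log N)^{O(1)}$ arrows. Let $s=4\lfloor\log_2C\rfloor+8$.

\subsection{Packing arrays}

We need two algebraic lemmas, proved in the appendices. For a tensor product $\Lambda=\bigotimes_i\Lambda_i$ of $K$-algebras, let $\Lambda_{\le j}$ be the span of the products that involve at most $j$ factors.

\begin{lemma}\label{lem:ext}
Let $M,M'$ be vector spaces over a central division $K$-algebra. Let $\phi:\Lambda_{\le2s}\to\Hom(M',M)$ be $K$-linear, and suppose that the block matrix $(\phi(B'B))_{B',B\in\Lambda_{\le s}}$ has rank at most $C$. Then $\phi(B)=\ell\rho(B)r$ on $\Lambda_{\le2s}$, for some linear maps $\ell,r$ and an algebra homomorphism $\rho:\Lambda\to\End\tilde M$ with $\dim\tilde M\le C$. Moreover, as $B$ ranges over $\Lambda_{\le s/2}$, the images of the maps $\rho(B)r$ span $\tilde M$, and the maps $\ell\rho(B)$ have no common kernel.
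\end{lemma}

Define $\Lambda_P$ like $\D_P$, but replace each $\zeta_p$ by a new central generator $\omega_p$ with $\omega_p^p=1$. It has one tensor factor for each prime. In its monomial basis, multiplication involves only the scalars $X^aY^b$.

\begin{lemma}\label{lem:morita}
Let $P>C$, and let $E$ be a central division $K$-algebra of degree coprime to that of $\D_P$. Suppose $\Lambda_P$ acts by linear maps on a space of dimension at most $C$ over $\D_P\otimes E$. Then the space is isomorphic to $\D_P\otimes M$ for an $E$-space $M$ of the same dimension, with $\omega_p=\zeta_p$ and with $x_p,y_p$ acting by left multiplication.
\end{lemma}

\paragraph{Indices.} Fix a large power of two $d$, an alphabet $\Sigma\supseteq\{0,\dots,d-1\}$ of size at most $d^{1+\delta}$, and a linear map $\mathrm{Enc}:\F_2^d\to\F_2^\Sigma$ with the following property: the product of two polynomials of degree less than $d$ is a linear function of the entrywise product of their encodings. Evaluation at $2d$ points of an extension field, followed by schoolbook multiplication, achieves $|\Sigma|=O(d\log^2d)$.

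By Behrend's construction~\cite{Beh}, for a large constant $B$ there is a set of at least $B^{1-\delta}$ integers in $[1,B/2)$ with no three-term progression. We may take its size to be a power of $|\Sigma|$. Using these integers as digits in base $B$ gives an injection $\iota:\Sigma^\kappa\to[1,P/2)^2$ with progression-free image, where $|\Sigma|^\kappa\ge(2P)^{2-3\delta}$.

Let $J$ consist of $\kappa$ positions for each prime in $(P,2P]$. Applying $\iota$ at each prime assigns a monomial $m_{\iota(\alpha)}$ to every $\alpha\in\Sigma^J$.

\paragraph{Array systems.} An \emph{array} is a set of parallel arrows indexed by $\Sigma^J$. A \emph{gate} is an $\F_2$-linear map on arrays that acts on at most three positions, tensored with the identity on the rest. An \emph{array system} has two kinds of relations:
\begin{itemize}
\item linear relations $\sum_i\mu_iG_iA_i=0$, with a bounded number of arrays $A_i$, gates $G_i$, and coefficients $\mu_i=X^aY^b$;
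\item entrywise products $A''=A\circ A'$.
\end{itemize}
Longer expressions are evaluated by introducing auxiliary arrays.

\paragraph{Packing.} Let $\Lambda_P$ act at every node, and replace each array $A$ by a single arrow $\hat A$. Its intended value is $\sum_\alpha m_{\iota(\alpha)}\otimes A(\alpha)$. At one prime $p$, projection onto the monomial $m_\gamma$ is the map
\[
Z\mapsto\sum_{\eta\in\{0,\dots,p-1\}^2}\omega_p^{\eta_2\gamma_1-\eta_1\gamma_2}\,m_\eta Zm_\eta^{-1},
\]
since $p^2=1$ in characteristic two. Multiplying it on the left by $m_\beta m_\gamma^{-1}$ moves that coefficient to $m_\beta$. So every gate becomes a sum of maps $Z\mapsto X^aY^b\,BZB'$, where the basis monomials $B,B'$ of $\Lambda_P$ involve at most three primes.

We impose relations saying that each $\hat A$ is supported on the image of $\iota$ at each prime, and we impose the translated linear relations. For a product $A''=A\circ A'$, start from $\hat A\hat A'$. At each prime in turn, using an auxiliary arrow, send $m_\gamma^2$ to $m_\gamma$ for $\gamma$ in the image of $\iota$ and kill all other monomials. Equate the result with $\hat A''$. Since the image of $\iota$ has no progressions and its sums are less than $p$, exactly the products $A(\alpha)A'(\alpha)$ survive.

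By Lemma~\ref{lem:morita}, in a representation of width at most $C$ over $\D_P\otimes E$, each arrow has a unique expansion $\sum_\gamma m_\gamma\otimes Z_\gamma$ with $Z_\gamma$ linear over $E$. So the representation is the packing of a representation of the array system over $E$. Each complete packed path equals $\sum_\gamma m_\gamma\otimes\Phi(v_\gamma)$, where the $v_\gamma$ are fixed $K$-combinations of old complete paths. Hence packing preserves soundness.

\paragraph{Unrolling.} It remains to express the action of $\Lambda_P$ by arrows. Replace each node by a chain of $2s+1$ nodes. Join consecutive nodes of the chain by one arrow for each element $\omega_p^ix_p^ay_p^b$, whose intended value is its image in $\D_P$. Add relations equating each path through a chain with $X^aY^b$ times a canonical spelling of its product. For each packed relation $R$ and all basis monomials $B,B'\in\Lambda_{\le s}$, impose $BRB'$, spelling the elements of $\Lambda_P$ along the chains.

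In a representation of width at most $C$, each chain defines a map $\phi$ as in Lemma~\ref{lem:ext}. The rank bound holds because its paths pass through the middle node. Write $\phi=\ell_\nu\rho_\nu r_\nu$ for the chain at $\nu$, and replace each arrow $Z$ from $\nu$ to $\nu'$ by $r_\nu Z\ell_{\nu'}$. The imposed relations become $\ell_\nu\rho_\nu(B)\,R\,\rho_{\nu'}(B')r_{\nu'}=0$, so $R=0$ by the last part of the lemma.

We thus obtain a representation of the packed system of width at most $C$. It gives the same values to complete paths, up to fixed maps at the two ends. Hence unrolling preserves soundness. A node with no action of $\Lambda_P$ is simply left as it is.

\subsection{Encoding the formula}

Identify the box $\Omega=\{0,\dots,d-1\}^J$ with a Boolean cube. By the choice of $P$,
\[
|\Omega|\ge N^{(1/2+2\delta)(2-5\delta)-o(1)}=N^{1+\Omega(1)}.
\]
Split $\Omega$ into groups of four using two of its bits. Writing $\varphi$ as a NAND circuit gives a permutation $\sigma$ of $\Omega$ such that $\varphi$ is satisfiable if and only if some $u\in\F_2^\Omega$ satisfies $u\circ\sigma=u$ and has, in each group, third entry equal to the NAND of the first two. The cycles of $\sigma$ tie together the occurrences of each wire. The output is tied to $\mathrm{NAND}(a,\mathrm{NAND}(a,a))=1$.

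A Bene\v{s} network~\cite{Ben} writes any permutation of the cube as a product of layers, each swapping some pairs across one bit. The bits are taken in a fixed order, forward and then backward. We let $t=0,\dots,R-1$ run through the layers for all integers in $(P,2P]$, so $R=O(P\log P)$. Let $\mathrm{Flip}_t$ flip the bit of layer $t$, and let it be the identity when the integer is composite.

Let $\Zs$ be the set of Boolean arrays $z=(u_0,\dots,u_R,w_0,\dots,w_{R-1})$ on $\Omega$ such that $u_0$ satisfies the NAND constraints, $u_R=u_0$, and
\[
u_{t+1}=u_t+w_t\circ(u_t+\mathrm{Flip}_tu_t).
\]
This set depends only on $N$. The formula is satisfiable if and only if some $z\in\Zs$ has $w=w^*$, where $w^*$ is the switch setting for $\sigma$.

We define an array system on nodes $0,\dots,2s$. Between consecutive nodes there are copies of the \emph{primary} arrays $u_t$, $w_t$ and $\mathbf 1$. Gates force them to vanish outside $\Omega$, and force $\mathbf 1$ to be constant on $\Omega$. On every two consecutive steps we impose the equations of $\Zs$ and the equations $A\circ A=A$, made homogeneous of degree two using $\mathbf 1$.

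We also need the entries to commute. View an array as the coefficient list of a polynomial in variables indexed by $J$. For all primary $A,A'$, and every Hasse derivative $\partial$ in at most $\log_2(2C)$ of the variables, impose
\begin{equation}\label{eq:comm}
\mathrm{Enc}(A)\circ\mathrm{Enc}(\partial A')=\mathrm{Enc}(\partial A')\circ\mathrm{Enc}(A).
\end{equation}
Here $\mathrm{Enc}$ is applied at every position, and on each side the left factor belongs to the earlier step. Every $z\in\Zs$ gives a representation $\ev_z$ over $K$.

\begin{claim}\label{clm:comm}
In a representation over $K$ of width at most $C$, we have $A(\alpha)A'(\beta)=A'(\beta)A(\alpha)$ for all $\alpha,\beta$.
\end{claim}

\begin{proof}
A matrix entry of $A(\xi)A'(\xi')-A'(\xi')A(\xi)$ has the form $f(\xi,\xi')=\sum_{i\le2C}f_i(\xi)g_i(\xi')$. Suppose it is nonzero. Let $\eta^e$ be the least monomial in $\eta$, in a monomial order, that occurs in $f(\xi,\xi+\eta)$. Let $S$ be its support.

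For $S_1,S_2\subseteq S$, consider the coefficient of $a^{e|S_1}b^{e|S\setminus S_2}$ in $f(\xi+a,\xi+b)$. Expanding in $\eta=b-a$ shows that it is zero when $\eta^{e|S_1}<\eta^{e|S_2}$, and nonzero when $S_1=S_2$. These coefficients form an invertible triangular matrix over $K(\xi)$. Its rank is at most $2C$, so $2^{|S|}\le2C$. But then~\eqref{eq:comm} says that the coefficient of $\eta^e$ is zero.
\end{proof}

Every auxiliary entry is a combination of primary paths. By the claim and the equations $A\circ A=A\circ\mathbf 1$, the map $\Phi$ is therefore a linear function on multilinear polynomials $f$ of degree at most $2s$ in the Boolean variables. Apply Lemma~\ref{lem:ext} with one factor $K[a]/(a^2-a)$ for each variable. The quadratic equations of $\Zs$ hold in $\rho$ by the last part of the lemma. Commuting idempotents can be diagonalized together, so
\begin{equation}\label{eq:diag}
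\Phi(f)=\ell\diag(f(z_i))\,r,\qquad z_i\in\Zs,
\end{equation}
and the images of $\diag(f(z_i))r$ with $\deg f\le s/2$ span the whole space. In particular, the array system is sound.

\subsection{Recording the instance}

Pack this system into $\D_P$. Let $x=\prod_px_p$ and $y=\prod_py_p$, and define
\[
c_0=x+Y^Ry,\qquad c_1(w)=\sum_{t<R}Y^t\sum_{\alpha\in\Omega}w_t(\alpha)\big(m_{\iota(\alpha)}+m_{-\iota(\alpha)}\big),\qquad c(z)=c_0+(X+1)c_1(w).
\]
Exponents are negated modulo each $p$. Let $c^*=c_0+(X+1)c_1(w^*)$, which is not in $K$. The next claim gives item 3 of Lemma~\ref{lem:system}.

\begin{claim}
If $c(z)$ and $c^*$ have the same minimal polynomial over $K$, then $w=w^*$.
\end{claim}

\begin{proof}
The two elements have the same reduced characteristic polynomial in $\D_P$, and its coefficients lie in $F[X,Y]$. Modulo $(X+1)^2$,
\[
\Nrd(\lambda-c(z))\equiv\Nrd(\lambda-c_0)\Big(1-(X+1)\sum_{j\ge0}\Trd\big(c_1(w)c_0^j\big)\lambda^{-j-1}\Big).
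\]
So $\Trd((c_1(w)-c_1(w^*))c_0^j)$ vanishes at $X=1$ for all $j$.

Let $L_1$ be the degree of $\D_P$. The elements $x,y$ commute up to a primitive $L_1$th root of unity. So for $j<L_1$, the power $c_0^j$ is a combination of the terms $Y^{Rb}x^ay^b$ with $a+b=j$, and its coefficients are nonzero Gaussian binomials.

The trace of $m_\gamma x^ay^b$ is nonzero exactly when $\gamma\equiv-(a,b)$ modulo every $p$. At $X=1$ it is then a nonzero constant times $Y^{\sum_p\lceil b/p\rceil}$. The exponents $t+Rb+\sum_p\lceil b/p\rceil$ are distinct for distinct pairs $(t,b)$. Hence $c_1(w)$ and $c_1(w^*)$ have the same coefficient of $Y^tm_\gamma$ whenever the pair $(a,b)\in[0,L_1)^2$ corresponding to $\gamma$ has $a+b<L_1$.

For $\gamma=\iota(\alpha)$, none of $a$, $b$, $a+b$ is divisible by any $p$. The pair for $-\gamma$ is then $(L_1-a,L_1-b)$, so one of $\gamma,-\gamma$ meets the condition. Thus $w_t(\alpha)=w_t^*(\alpha)$.
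\end{proof}

We add two arrows $\mathsf a,\mathsf b$ between nodes $0$ and $1$ of the packed system. They are the linear functions of the primary entries that represent $1$ and $c(z)$, with $\mathbf 1$ supplying the constant terms. We define them by auxiliary arrows, moving monomials one prime at a time and using Horner's rule for the powers of $Y$.

Next we add a new first node, with no action of $\Lambda_P$. We join it to node $0$ by arrows $\mathsf e_0,\dots,\mathsf e_{hC-1}$ and impose
\[
\mathsf e_{j+1}\mathsf a=\mathsf e_j\mathsf b.
\]
Put $\ev_z(\mathsf e_j)=c(z)^j$. Multiplying this relation by products of primary entries and using~\eqref{eq:diag} gives
\[
\big(\mathsf e_{j+1}\ell-\mathsf e_j\ell\diag(c(z_i))\big)\diag(f(z_i))\,r=0\qquad\text{whenever }\deg f\le s/2.
\]
By the spanning property, $\mathsf e_j\ell=\mathsf e_0\ell\diag(c(z_i))^j$. So the enlarged system is sound. Unroll it to obtain a sound system $\mathcal S_1$ over $\D_P$.

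\subsection{The second packing}

The system $\mathcal S_1$ has a short description. We let every sequence of auxiliary arrows run over all integers in $(P,2P]$, doing nothing at composite ones. Then an arrow, a relation, or a term of a relation is named by a bounded number of integers of size $P^{O(1)}$. Computing a term from its name requires only primality tests, the map $\iota$, and arithmetic on these integers. No arithmetic in $F$ is needed, which is the reason for introducing the $\omega_p$.

So there are Boolean circuits of size $t_0=(\log P)^{O(1)}$ that recognize the names of arrows, and that on input $(i,\sigma)$ output the $\sigma$th term of relation $i$, or zero.

We rewrite $\mathcal S_1$ as an array system with $O(t_0)$ positions. For each pair of nodes other than the first, place the arrows between them in one array, indexed by their names.

If a circuit of size $O(t_0)$ computes a partial function $f$, then the lookup $i\mapsto A(f(i))$, with value zero where $f$ is undefined, is obtained from $A$ by $O(t_0)$ gates. First copy $A$ along fresh positions holding $i$. Then write the wire values of the test ``$f(i)$ equals the name'' into further fresh positions, and delete the entries that fail. Finally sum over all positions except those of $i$.

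Lookups let us force the entries that are not names to be zero. For each sequence of nodes and each coefficient $X^aY^b$, they also give arrays indexed by $(i,\sigma)$ that hold the successive arrows of the terms of that type. Multiplying these entrywise, summing over $\sigma$, and adding the boundedly many types expresses the relations.

The relations that start at the first node have the form $\mathsf e_{j+1}\alpha_i=\mathsf e_j\beta_i$. Form the arrays $\alpha,\beta$ as above. For every $j<hC$, introduce a constant array $E_j$ with entries $\mathsf e_j$, and the arrays $E_j\circ\alpha$ and $E_j\circ\beta$. Then equate $E_{j+1}\circ\alpha$ with $E_j\circ\beta$. No other array starts at the first node.

This array system has $t_0^{O(1)}$ arrays and the same representations as $\mathcal S_1$. Each of its entries is a combination of paths of $\mathcal S_1$, so it is sound. Choose $P'=t_0^{O(1)}$ large enough to supply the positions. Pack into $\D_{P'}$, with $E=\D_P$, and unroll.

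\begin{proof}[Proof of Lemma~\ref{lem:system}]
The resulting system is sound over $\D$. It has $O(s^3)$ nodes, $(\log\log N)^{O(1)}$ arrows, and exponents $O(s)$. Its intended values are obtained from Boolean arrays and $c(z)$ by sums, products of bounded length, multiplication by $Y^t$ with $t\le R$ and by $X+1$, and moving monomials. They therefore lie in $\Ord$ and have height $(\log N)^{O(1)}$.

Every complete path leaves the first chain by an arrow derived from exactly one $E_j$. Changing $j$ groups the paths into the sequences of item 2, because $c(z)\in\D_P$ commutes with $\D_{P'}$. The path that uses $E_0$, identity arrows and the arrays $\mathbf 1$, through both packings, is a product of nonzero elements of $\D$. Item 3 was proved above.
\end{proof}

\section{Small Set Vertex Expansion}

\begin{proof}[Proof of Theorem~\ref{thm:ssve}]
Take the instance of Theorem~\ref{thm:main} with $q=2$. Add a clique on $4k$ vertices and join it completely to $V$. The graph has $O(m)$ vertices.

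A set of at most $2k$ vertices that is not contained in $U$ has at least $2k$ outside neighbors in the clique, so its expansion is at least $1$. If $\varphi$ is unsatisfiable, every set of size at most $2k$ therefore has expansion at least $m^{-\eps}$. If $\varphi$ is satisfiable, some set of size $k$ has expansion at most $m^{-1/4+2\eps}$. Rescaling $\eps$ completes the proof.
\end{proof}

\section{Discussion}

Our reduction is subexponential, and it does not show NP-hardness. The intended solution is a subspace, described by $O(\log^2m)$ bits. So the time bound in Corollary~\ref{cor:main} is essentially the best that such solutions can give.

The sets in our instances have size $m^{o(1)}$. The reduction gives no hardness for sets of size two, and it does not decide whether the log-density exponent for D$k$S is optimal. It also does not prove the Hypergraph Dense versus Random conjecture. It shows that the two lower bounds for M$k$U derived from that conjecture in~\cite{CDM} follow from the hardness of 3SAT.

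\appendix

\section{Proof of Lemma~\ref{lem:ext}}

Put $j_0=\lfloor\log_2C\rfloor+1$ and $t=s/2=2j_0+2$. Say that elements of $\Lambda_{\le j}$ have degree at most $j$. For $v\in M'$, write $[B,v]$ for the column $B'\mapsto\phi(B'B)v$.

\emph{Low degrees span.} Let $a_1,\dots,a_j$ come from distinct factors, where $j_0\le j\le t$, and put $a_S=\prod_{i\in S}a_i$. The $2^j>C$ columns $[a_S,v]$ are dependent. Let $S_0$ be maximal among the sets with a nonzero coefficient in a dependency.

Evaluate the dependency on the rows $B'a_{[j]\setminus S_0}$ with $\deg B'\le t$. The set $S_0$ contributes $[a_{[j]},v]$. Every other set misses an index of $S_0$, so it contributes a column of degree less than $j$. Thus, in the submatrix of rows and columns of degree at most $t$, the columns of degree less than $j_0$ span all columns. By symmetry the same holds for rows.

\emph{The homomorphism.} Let $\tilde M$ be the column space of this submatrix. For $a$ in one factor and $\deg B<t$, put $\rho(a)[B,v]=[aB,v]$. A vanishing combination of such columns is sent to a combination that vanishes on rows of degree less than $t$, and hence on all rows. So $\rho(a)$ is well defined.

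Checking on columns of degree less than $j_0$ shows that $\rho$ is a homomorphism on each factor and that different factors commute. So $\rho$ extends to $\Lambda$. Let $rv=[1,v]$, and let $\ell$ evaluate a column at $B'=1$. Then $\phi=\ell\rho r$ in degree at most $t$. The spanning and kernel properties hold because columns and rows of degree less than $j_0$ span, and $2j_0\le t$.

\emph{High degrees.} The difference $\phi'=\phi-\ell\rho r$ vanishes in degree at most $t$, and its block matrix has rank at most $2C$. Suppose it is nonzero. Choose $j$ minimal such that some scalar entry of $\phi'(a_1\cdots a_j)$ is nonzero. Then $t<j\le2s$.

Take that entry in the rows $a_{[j]\setminus S}$ and the columns $a_{S'}$, where $|S|=|S'|=\lfloor j/2\rfloor$. By minimality it is nonzero exactly when $S=S'$. So the rank is at least $\binom j{\lfloor j/2\rfloor}\ge2^{j_0+1}>2C$, a contradiction. \qed

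\section{Proof of Lemma~\ref{lem:morita}, and the size of the field}\label{app:alg}

\begin{proof}[Proof of Lemma~\ref{lem:morita}]
Let $\D'=\D_P\otimes E$ have degree $L'$. Each prime $p\in(P,2P]$ divides $L'$ exactly once. The operator $\omega_p$ is diagonalizable with eigenvalues $\zeta_p^u$. Consider a nonzero eigenspace, of dimension $c\le C<p$. Then $x_p,y_p$ act on it as elements of $\mathrm{Mat}_c(\D')$, a central simple algebra of degree $cL'$.

If $u=0$, they generate the field $K(X^{1/p},Y^{1/p})$. Its degree $p^2$ would divide $cL'$, which is impossible.

If $u\ne0,1$, they generate a symbol algebra whose Brauer class is $u^{-1}$ times that of the $p$-factor of $\D'$. Its centralizer has degree $cL'/p$, and the class of the centralizer has a nonzero $p$-part. So $p$ divides $cL'/p$, which is again impossible.

Hence $\omega_p=\zeta_p$ for every $p$, and the action factors through $\D_P$. By the Skolem--Noether theorem it is conjugate to left multiplication.
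\end{proof}

\paragraph{The field.} The field $\F_{2^e}$ contains all the required roots of unity if $e$ is a multiple of $e_0=\operatorname{lcm}\{p-1:p\le2P\text{ prime}\}$. We check that $\log e_0=o(P)$. Fix $\eta>0$. Primes up to $\eta P$ and all higher prime powers contribute $O(\eta P)+o(P)$ to $\log e_0$.

A prime $r>\eta P$ divides $e_0$ only if $jr+1$ is prime for some $j\le2/\eta$. By Brun's upper bound sieve~\cite{HR}, for each fixed $j$ there are $O_j(P/\log^2P)$ such primes $r\le2P$. They contribute $o(P)$.

As $\eta$ was arbitrary, $e_0=L^{o(1)}$. We take $F=\F_{2^e}$ with $e=e_0\cdot\log_2h\cdot\lceil10\log_2L\rceil$.

\end{document}
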